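\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{theoremn}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
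\newcommand{\Af}{\mathbb A_f}
\newcommand{\sK}{\mathsf K}
\newcommand{\oX}{\overline X}
\newcommand{\oT}{\overline T}
\newcommand{\Ig}{\mathrm{Ig}}
\def\bibaut#1{{\sc #1}}

\begin{document}

\title[Rigidity of Shimura varieties in positive characteristic]{On the rigidity of moduli of abelian varieties and of Shimura varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calabi and Vesentini showed that a compact quotient of an irreducible bounded symmetric domain of dimension at least two has no infinitesimal deformations. We prove a version of their theorem in positive characteristic.

For $g\geq 3$ the stack $\cA_g$ of principally polarized abelian varieties and its level covers are rigid over every field. For $g\geq 2$ the toroidal compactifications of the level covers have no locally trivial deformations as pairs. More generally, a Shimura variety of abelian type is rigid modulo every odd prime of good ordinary reduction, provided that none of its simple factors is a curve or has boundary of codimension two. In the compact case it follows that the integral canonical model is the only lifting of its special fiber.
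\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The stack $\cA_g$ of principally polarized abelian varieties is smooth over $\ZZ$, and a Shimura variety of abelian type has a canonical smooth model at each odd prime where its level is hyperspecial \cite{Ki}. Over $\mathbb C$, locally symmetric varieties are the classical examples of rigid varieties. E. Calabi and E. Vesentini \cite{CV} proved that $H^1(X,T_X)=0$ when $X$ is a compact quotient of an irreducible bounded symmetric domain of dimension at least two.

P. Hacking \cite{Hac} proved that $\overline{\mathcal M}_{g,n}$ is rigid in characteristic zero, and presented this as an analogue of the rigidity of locally symmetric varieties. B. Fantechi and A. Massarenti \cite{FM} began the study of the question in positive characteristic. They proved that $\overline M_{0,n}$ is rigid over any field, and used this to lift its automorphisms to the Witt vectors.

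Here we treat the locally symmetric varieties themselves. For a single compact variety, semicontinuity gives rigidity outside a finite set of primes, but this set is unknown and could grow with the level. Vanishing theorems for automorphic bundles modulo $p$ were obtained by K.-W. Lan and J. Suh \cite{LS} and by T. Alexandre \cite{Al}. They rest on the method of Deligne and Illusie, and require $p$ to be large with respect to the dimension, together with conditions on the weight. Our method uses no form of Kodaira vanishing. For the moduli space $\cA_{g,N}$ of principally polarized abelian varieties with full level $N$ structure it works in all characteristics.

\begin{theoremn}\label{main1}
Let $K$ be any field and let $N\geq 1$ be invertible in $K$. If $g\geq 3$ then
$$H^1(\cA_{g,N}^K,T_{\cA_{g,N}^K})=0.$$
Hence $\cA_g^K$ and $\cA^K_{g,N}$ are rigid. For $N\geq 3$ so is the Satake compactification $\Proj\bigoplus_mH^0(\cA^K_{g,N},\omega^m)$.

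If $g\geq 2$, $N\geq 3$ and $\overline{\cA}{}^K_{g,N}$ is a smooth projective toroidal compactification with boundary $D$, then
$$H^1(\overline{\cA}{}^K_{g,N},T(-\log D))=0.$$
\end{theoremn}

For other Shimura varieties we need a prime $v$ of the reflex field $E$ with $E_v=\QQ_p$. In the Hodge type case this says that the reduction contains ordinary points. The condition holds for a set of primes of $E$ of density one. It always holds if $E=\QQ$, as for Hilbert modular varieties and for the orthogonal Shimura varieties which receive the periods of K3 surfaces.

\begin{theoremn}\label{main2}
Let $(G,\cD)$ be a Shimura datum of abelian type with reflex field $E$. Let $p$ be an odd prime, $v|p$ a prime of $E$ with $E_v=\QQ_p$, and $\sK$ a neat level which is hyperspecial at $p$. Let $\mathcal X$ be a connected component of the integral canonical model over $W(\overline{\FF}_p)$, and $X$ its special fiber. Assume that each $\QQ$-simple factor of the adjoint datum has dimension at least two, and that its Baily--Borel boundary is empty or of codimension at least three. Then
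$$H^0(X,T_X)=H^1(X,T_X)=0.$$
If $X$ is projective and $R$ is a complete noetherian local ring with residue field $\overline{\FF}_p$, then every proper flat lifting of $X$ to $R$ is uniquely isomorphic to $\mathcal X\otimes R$.
\end{theoremn}

In particular the theorem applies to compact Shimura varieties uniformized by a ball of dimension at least two. Curves have to be excluded, since they deform. A simple factor has boundary of codimension two only for Hilbert modular surfaces, Picard modular surfaces and Siegel threefolds. Theorem \ref{core} covers these in logarithmic form. We make no claim when $E_v\neq\QQ_p$.

The Hasse--Witt map defines a $p$-linear endomorphism $\phi$ of $T_X$. We show that on $H^1(X,T_X)$ it is injective and has no non-zero fixed vector. In Section \ref{frob} we interpret fixed vectors as \'etale neighborhoods of the locus where $\phi$ is nilpotent, so that a connectedness property rules them out. Section \ref{review} collects the facts on Shimura varieties that we use, and in Section \ref{eo} we establish the connectedness property for the union of the Ekedahl--Oort strata of dimension at most one.

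In Section \ref{hecke} we use Hecke operators to prove that $T_X$ is strongly semistable, and deduce a substitute for the Bochner principle. This gives the injectivity of $\phi$ in Section \ref{inj}. The proofs of the two theorems are completed in Section \ref{final}, except for abelian surfaces in characteristic two, which are treated in Appendix \ref{app}.

Several ideas come from elsewhere. The link between \'etale neighborhoods and connectedness is classical in formal geometry, see \cite{Ba}. The connectedness of the one-dimensional Ekedahl--Oort locus of $\cA_g$ is proved in \cite{Oo}. Lemma \ref{stab} is a form of the local stabilizer principle of Chai and Oort, see \cite{Ch}, \cite{vH}. Endomorphisms of rank one play the same role in Section \ref{inj} as in the theory of $G$-structures of finite type \cite{GQS}.

\section{Frobenius and rigidity}\label{frob}

Throughout the paper $k=\overline{\FF}_p$, and $F$ denotes the absolute Frobenius. A scheme or stack is \emph{rigid} if all its infinitesimal deformations are trivial. For a smooth scheme or Deligne--Mumford stack this follows from $H^1(T)=0$.

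In this section $X^*$ is a normal irreducible projective variety over $k$, and $X\subset X^*$ is a smooth open subset whose complement has codimension $c\geq 2$. We put $c=\infty$ if $X=X^*$. Let $\cV$ be a vector bundle on $X$ with a $p$-linear endomorphism $\phi$. We say that $\phi$ is invertible at a point if its linearization $F^*\cV\to\cV$ is.

\begin{Definition}
A non-empty closed subset $S\subset X^*$ is \emph{universally connected} if its inverse image is connected in every irreducible variety which is finite and surjective over $X^*$.
\end{Definition}

\begin{Proposition}\label{fixed}
Let $S\subset X^*$ be universally connected and contained in $X$. Assume that $\phi$ is nilpotent on the fibers of $\cV$ at the points of $S$, and invertible at the generic point of each prime divisor of $X$ disjoint from $S$. Then $\phi$ fixes no non-zero class in $H^1(X,\cV)$.
\end{Proposition}
\begin{proof}
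View $\cV$ as a group scheme over $X$. The endomorphism $1-\phi$ is \'etale and surjective. So its kernel $\mathcal K$ is affine and \'etale over $X$, and a class fixed by $\phi$ is induced by a $\mathcal K$-torsor $Y\to X$. We have to find a section of this affine \'etale morphism. It is an isomorphism over $S$, and it is finite over the open set where $\phi$ is invertible.

Let $Y^0$ be the connected component of $Y$ containing the inverse image $S'$ of $S$. Let $Y^*$ be the normalization of $X^*$ in the function field of $Y^0$. By Zariski's main theorem $Y^0$ is open in $Y^*$. Thus $S'$ is open in the inverse image of $S$ in $Y^*$. It is also closed there, being complete, and so it is the whole inverse image. The finite map $Y^*\to X^*$ therefore has a fiber consisting of one point, at which the map is \'etale. Hence it has degree one, and $Y^0\to X$ is an open immersion.

The image of $Y^0$ contains $S$ and the open set over which $Y$ is finite. So it contains all points of codimension one. Since $Y$ is affine over the normal variety $X$, the resulting section extends to $X$.
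\end{proof}

\begin{Lemma}\label{linear}
Assume that $\phi$ is injective on $H^1(X,\cV)$ and fixes no non-zero class. Then every finite-dimensional $\phi$-stable subspace of $H^1(X,\cV)$ is zero. If $c\geq 3$ then $H^1(X,\cV)=0$.
\end{Lemma}
\begin{proof}
A finite-dimensional $k$-vector space with an injective $p$-linear endomorphism is spanned by fixed vectors. Let $j:X\to X^*$ be the inclusion. If $c\geq 3$, then $j_*\cV$ and $R^1j_*\cV$ are coherent by Grothendieck's finiteness theorem \cite[VIII, 2.3]{Gr}, so $H^1(X,\cV)$ is finite-dimensional.
\end{proof}

\begin{Lemma}\label{formal}
The condition $H^0(T)=H^1(T)=0$ passes from smooth varieties to their products and to their stack quotients by finite groups. If it holds for $X$ then $X^*$ is rigid. If moreover $X$ is projective, then any two proper flat liftings of $X$ to a complete noetherian local ring with residue field $k$ are uniquely isomorphic.
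\end{Lemma}
\begin{proof}
The first claim follows from the K\"unneth formula and the Hochschild--Serre spectral sequence. The order of the group does not matter, because $H^0(T)=0$.

Let $Y$ be an infinitesimal deformation of $X^*$. Since $\cO_{X^*}=j_*\cO_X$, induction on the length of the base gives $\cO_Y=j_*(\cO_Y|_X)$. So $Y$ is trivial if its restriction to $X$ is.

Finally, the obstruction to extending an isomorphism of liftings over a small extension lies in $H^1(T_X)$, and the extensions form a torsor under $H^0(T_X)$. We get a unique isomorphism of formal liftings, which is algebraic by Grothendieck's existence theorem. Compare \cite[Section 1]{FM}.
\end{proof}

\section{A review of Shimura varieties in positive characteristic}\label{review}

From now on, up to and including Theorem \ref{core}, we make the following assumption.
\begin{itemize}
\item[(H)] The datum $(G,\cD)$ is of Hodge type, $G^{ad}$ is simple over $\QQ$, and $n=\dim\cD\geq 2$. The level is $\sK=\sK_p\sK^p$, with $\sK_p$ hyperspecial and $\sK^p$ sufficiently small, and $E_v=\QQ_p$. Either $p>2$, or $(G,\cD)$ is the Siegel datum.
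\end{itemize}
Let $X$ be a connected component of the special fiber over $k$ of the integral canonical model, and put $T=T_X$. Let $\mathcal H$ be the first de Rham cohomology of the abelian scheme over $X$, let $\EE\subset\mathcal H$ be the Hodge bundle, and put $\omega=\det\EE$.

\subsection{Notation}
We also write $G$ for the reduction modulo $p$ of the reductive model given by $\sK_p$, and $\sigma$ for its Frobenius. As $E_v=\QQ_p$, we may take the Hodge cocharacter $\mu$ to be defined over $\ZZ_p$. Let $L$ be its centralizer, $P\supset L$ the parabolic subgroup stabilizing the Hodge filtration, and $Q\supset L$ the opposite one. Let $L^{sc}$ be the simply connected cover of the derived group of $L$. Put
$$U=\Lie R_u(Q)\cong\Lie G/\Lie P.$$
This is a representation of $L$ over $\FF_p$. Choose a Borel subgroup $B\subset Q$ and a maximal torus of $B\cap L$, both over $\FF_p$, and let $\Psi$ be the set of roots in $U$.

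We have $U_k=\bigoplus_\tau U_\tau$, where $\tau$ runs over the simple factors of $G^{ad}_k$ on which $\mu$ is non-trivial. Put $n_\tau=\dim U_\tau$. Exactly one simple root $\alpha_\tau$ occurs in $U_\tau$. It is the lowest weight of $U_\tau$, and it has coefficient one in the highest root of $\tau$.

Each $U_\tau$ is a space of rectangular, symmetric or alternating matrices, or the standard representation of an orthogonal group in at least three variables. If $p>2$ it is irreducible with restricted highest weight, and so it is irreducible under $L^{sc}(\FF_p)$ by \cite[13.3]{St}.

The Frobenius permutes the factors $\tau$. For an orbit $o$ we put $U_o=\bigoplus_{\tau\in o}U_\tau$. Let $\mathfrak l\subset\End(U)$ be the image of $\Lie(L/Z_G)$, where $Z_G$ is the center of $G$. Then $\mathfrak l_k=\bigoplus\mathfrak l_\tau$ with $\mathfrak l_\tau\subset\End(U_\tau)$.

\begin{Definition}
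A factor $\tau$ is \emph{of projective type} if it is fixed by $\sigma$ and the corresponding factor of $G/P$ is a projective space.
\end{Definition}

\subsection{Known results}\label{known}
We use the following four groups of facts.

\smallskip
\noindent(A) \emph{Compactifications} \cite{MP}, \cite{FC}. There is a smooth projective toroidal compactification $\oX$, with normal crossing boundary $D$, which lifts to $W(k)$. The bundle $\omega$ extends to a semiample bundle on $\oX$. It defines a morphism $\pi:\oX\to X^*$ with connected fibers onto a normal projective variety. The map $\pi$ embeds $X$ as an open subset with complement $\pi(D)$. The codimension $c\geq2$ of $\pi(D)$ is that of the Baily--Borel boundary over $\mathbb C$.

\smallskip
\noindent(B) \emph{The zip morphism} \cite{Zh}, \cite[Theorem 6.2.1]{GK}, \cite[Theorem 1.2]{An}. Let $\mathcal E\subset P\times Q$ be the group of pairs $(a,b)$ whose images in $L$ satisfy $\bar b=\sigma(\bar a)$. It acts on $G$ by $\mathbf g\mapsto a\mathbf gb^{-1}$. The Hodge and conjugate filtrations and the Cartier isomorphism define a smooth morphism
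$$\zeta:\oX\to[\mathcal E\backslash G].$$
In particular there is an $L$-torsor $\mathcal P$ on $\oX$. Its associated bundles are the reductions of the canonical extensions of automorphic bundles \cite[Section 4.3]{MP}. By Kodaira--Spencer, the bundle $\oT$ associated with $U$ restricts to $T$ on $X$. We write $T_\tau$, $T_o$, $\oT_\tau$ and $\mathfrak l_X\subset\End(T)$ for the bundles associated with $U_\tau$, $U_o$ and $\mathfrak l$.

\'Etale locally $\zeta$ is given by a map $\mathbf g$ to $G$, and the formula
\begin{equation}\label{phi}
\phi(u)=\Ad(\mathbf g)\sigma(u)\mod \Lie P
\end{equation}
defines a $p$-linear endomorphism of $\oT$. It preserves each $T_o$. In terms of the inclusion $T\subset\Hom(\EE,\mathcal H/\EE)$, the vector $\phi(u)$ is induced by the composite
\begin{equation}\label{phi2}
\mathcal H\twoheadrightarrow F^*\EE\xrightarrow{F^*u}F^*(\mathcal H/\EE)\hookrightarrow\mathcal H,
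\end{equation}
where the outer maps are Verschiebung and Frobenius. Thus $\phi$ is the restriction of the tensor square of the Hasse--Witt map.

\smallskip
\noindent(C) \emph{Ekedahl--Oort strata} \cite[Theorem 7.5]{PWZ}, \cite[Theorem 3.2.3 and Section 4]{GK}, \cite{Bo}. Let $w_0$ and $w_{0,L}$ be the longest elements of the Weyl groups of $G$ and $L$, and put $z=w_{0,L}w_0$. Every $\mathcal E$-orbit contains a representative of an element $zw$, where $w$ is in the Weyl group and the orbit has dimension $\dim P+\ell(w)$. Its inverse image in $\oX$ is called a stratum, and is smooth of dimension $\ell(w)$. On the closure of each stratum, some positive power of $\omega$ has a section whose non-vanishing locus is the stratum.

\smallskip
\noindent(D) \emph{The ordinary locus.} The inverse image in $X$ of the open orbit $PQ$ is the ordinary locus $X^{ord}$. Over it $\mathcal P$ reduces to an $L(\FF_p)$-torsor $\Ig$, the Igusa cover. Its monodromy contains the image of $L^{sc}(\FF_p)$ by \cite[Theorem B]{KS}. The reduction defines a flat connection $\nabla$ on $\mathcal P|_{X^{ord}}$. On $\Ig$ we have $T=U\otimes\cO$, with $\nabla=1\otimes d$ and $\phi(u\otimes f)=u\otimes f^p$. So on $X^{ord}$ the map $\phi$ is a bijection from $T$ onto the sheaf of horizontal sections of $T$.

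The completion of the integral model at an ordinary point is a formal subtorus of the Serre--Tate torus, and its origin is a special point \cite{No}, \cite{SZ}. For $u\in U$ let $\theta_u$ be the vector field $u\otimes 1$ on $\Ig$. By Katz's formula for the Kodaira--Spencer map \cite[3.7.1]{Ka}, on each such completion $\theta_u$ is the invariant vector field defined by a cocharacter. Hence
\begin{equation}\label{theta}
[\theta_u,\theta_{u'}]=0,\qquad\theta_u^p=\theta_u.
\end{equation}
In particular $\nabla$ is torsion free on $T$.

\begin{Remark}
For the Siegel datum with $p=2$ see \cite{FC}, \cite{EG} and \cite{Bo}. In that case we need the smoothness of $\zeta$ only on $X$. Along $D$ it serves to show that the components of $D$ are generically ordinary, and that the strata of dimension at most one avoid $D$. Both facts are classical for $\cA_{g,N}$. The second holds because those strata have $p$-rank zero.
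\end{Remark}

\subsection{First consequences}
Put $\kappa_\tau=-c_1(\oT_\tau)$.

\begin{Lemma}\label{numbers}
The number $\kappa_\tau\cdot\omega^{n-1}/n_\tau$ is positive and independent of $\tau$. If $n_\tau\geq 2$ then $\kappa_\tau^2\cdot\omega^{n-2}>0$.
\end{Lemma}
\begin{proof}
We may compute over $\mathbb C$. On the derived group, the characters defining $\omega$ and $\sum\kappa_\tau$ are given, up to non-zero constants, by pairing with $\mu$. The pairings are the trace form of the symplectic representation and the Killing form. On each absolutely simple factor the ratio of these forms is a rational number. Both forms are defined over $\QQ$ and the factors are Galois conjugate, so this number does not depend on the factor. Hence in intersection numbers $\omega$ is a multiple of $\sum\kappa_\tau$, and a positive one since both classes are big.

By Hirzebruch--Mumford proportionality \cite{Mu}, a monomial of degree $n$ in the $\kappa_\tau$ vanishes unless it is $\prod\kappa_\tau^{n_\tau}$. So, up to positive constants independent of $\tau$, we have $\kappa_\tau\cdot\omega^{n-1}=n_\tau$ and $\kappa_\tau^2\cdot\omega^{n-2}=n_\tau(n_\tau-1)$.
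\end{proof}

The complement of $PQ$ in $G$ is the union of the Schubert divisors $\overline{Ps_{\alpha_\tau}Q}$. Their inverse images $Z_\tau\subset\oX$ are reduced divisors, because $\zeta$ is smooth.

\begin{Lemma}\label{local}
No component of $D$ lies in $Z_\tau$. \'Etale locally at a generic point of $Z_\tau$, the linearization of $\phi$ has matrix
$$\bar a\cdot\alpha_\tau^\vee(t)\cdot\bar b,$$
where $t$ is a uniformizer and $\bar a,\bar b$ are regular maps to $L$. The exponents of $t$ in $\alpha_\tau^\vee(t)$ lie in $\{0,1,2\}$, and are zero outside $U_\tau$. If $\tau$ is of projective type, those on $U_\tau$ lie in $\{1,2\}$.
\end{Lemma}
\begin{proof}
The divisor $Z_\tau$ is reduced at every level and compatible with pull-back. Any given component of $D$ ramifies in a toroidal compactification of some deeper level. This proves the first claim.

Put $\alpha=\alpha_\tau$ and let $i:SL_2\to G$ be the corresponding homomorphism. The map $P\times SL_2\times Q\to G$ given by $(a,h,b)\mapsto a\,i(h)\,b$ is smooth. Indeed $\Lie P$ contains the Borel subalgebra opposite to $\Lie B$, the factor $SL_2$ provides the root $\alpha$, and $\Ad(i(h))\Lie Q$ contains all other positive root spaces. The inverse image of $\overline{Ps_\alpha Q}$ is the divisor where the upper left entry $t$ of $h$ vanishes.

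So \'etale locally we can write $\mathbf g=a\,i(h)\,b$, and then $t$ is a uniformizer. Where $t\neq0$ we have $i(h)\in R_u(P)\,\alpha^\vee(t)\,R_u(Q)$, and \eqref{phi} gives the formula.

The exponents are the numbers $\langle\beta,\alpha^\vee\rangle$ with $\beta\in\Psi$. They are non-negative since $\alpha+\beta$ is not a root, and at most two since the root system is classical. In the projective case they are $2$ for $\beta=\alpha$, and $1$ for the other roots of $U_\tau$.
\end{proof}

\begin{Lemma}\label{euler}
Let $\tau$ be of projective type and put $M=\cO(Z_\tau)$. Then $Z_\tau$ is smooth, and there is a vector bundle $\mathcal W$ on $\oX$ with exact sequences
$$0\to\cO\to\mathcal W\to\oT_\tau\to0,\qquad 0\to F^*\oT_\tau\otimes M\to\mathcal W\to M\to 0.$$
In particular $(n_\tau+1)c_1(M)=(p-1)\kappa_\tau$. If $n_\tau=1$ then $M^{p+1}$ is trivial on $Z_\tau$.
\end{Lemma}
\begin{proof}
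Write the factor $\tau$ as $PGL(W)$, in such a way that $P$ stabilizes a line $W^1$ and $Q$ a complementary hyperplane $W^0$. Then $U_\tau=\Hom(W^1,W^0)$. Let $\mathcal W$ be the bundle associated with the representation $\Hom(W^1,W)$ of $P$. This gives the first sequence.

The hyperplanes $\mathbf gW^0$ define a subbundle $\mathcal W'$ with $\Hom(\mathcal W/\mathcal W',\mathcal W')\cong F^*\oT_\tau$. The composite $\cO\to\mathcal W/\mathcal W'$ vanishes where $W^1\subset\mathbf gW^0$. This condition defines a smooth divisor of $G$, whose inverse image is $Z_\tau$. So $\mathcal W/\mathcal W'\cong M$, which gives the second sequence.

The formula for $c_1(M)$ follows by taking determinants. If $n_\tau=1$ the two sequences coincide on $Z_\tau$, so there $\oT_\tau\cong M$ and $\oT_\tau^{\,p}\otimes M\cong\cO$.
\end{proof}

\section{The Ekedahl--Oort strata of dimension at most one}\label{eo}

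Let $X_i\subset\oX$ be the union of the strata of dimension at most $i$, with its reduced structure.

\begin{Proposition}\label{chain}
Each $X_i$ is a union of fibers of $\pi$. The set $X_1$ is contained in $X$, is universally connected in $X^*$, and meets every prime divisor of $X$.
\end{Proposition}
\begin{proof}
We show by descending induction that $X_i=\pi^{-1}(X_i^*)$, where $X_i^*\subset X^*$ is the common zero set of $n-i$ sections of positive powers of $\omega$. Assume this for some $i\geq1$. Take the sections of (C) on the closures of the $i$-dimensional strata, raised to a common weight, and the zero section on $X_{i-1}$. They agree set-theoretically on overlaps. So after raising them to a power of $p$ they glue to a section on $X_i$ with zero set $X_{i-1}$. The proper map $X_i\to X_i^*$ has connected fibers, hence a further $p$-power descends to $X^*_i$. By ampleness a power of this extends to $X^*$, which completes the induction.

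Thus in a suitable projective embedding $X_i^*$ is a section of $X^*$ by $n-i$ hyperplanes. It follows that $X_0$ is non-empty and that $X_1^*$ meets every divisor of $X^*$. By the connectedness theorem \cite[Theorem 2.1]{FL}, $X_1^*$ is universally connected. In particular $X_1$ is connected.

Suppose that $X_1$ contains a point of $D$. Since $c\geq2$, the fiber of $\pi$ through that point contains a complete curve $C$, which is then an irreducible component of $X_1$. The set $X_0$ is finite and is a union of fibers, so it is disjoint from $C$. As $X_1\setminus X_0$ is smooth, $C$ is a connected component of $X_1$. Hence $C=X_1$, which contradicts $X_0\neq\emptyset$.
\end{proof}

\begin{Lemma}\label{nilp}
The endomorphism $\phi$ of $T_o$ is nilpotent at all points of $X_1$, unless $o=\{\tau\}$ with $n_\tau=1$.
\end{Lemma}
\begin{proof}
By (C) we may assume that $\mathbf g$ represents $zw$, where $w$ is the identity or a simple reflection. By \eqref{phi}, $\phi$ sends the root space of $\beta\in\Psi$ to that of $zw\sigma\beta$ if this root is in $\Psi$, and to zero otherwise.

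The set $z^{-1}\Psi=w_0\Psi$ consists of negative roots, while $\sigma\beta$ is positive. So the image can be non-zero only if $w=s_\alpha$ and $\sigma\beta=\alpha$. In that case $zw\sigma\beta=w_{0,L}(-w_0\alpha)$. If this root is in $\Psi$, then the simple root $-w_0\alpha$ is the lowest weight of some $U_\tau$, and $w_{0,L}(-w_0\alpha)$ is the highest root of the factor $\tau$ containing $\alpha$.

Thus $\phi$ has rank at most one. It fails to be nilpotent only if the simple root $\sigma^{-1}\alpha$ is the highest root of $\tau$. Then $\tau$ is of type $A_1$ and fixed by $\sigma$, and $\phi$ vanishes on the other summands.
\end{proof}

\begin{Corollary}\label{ball}
If $\tau$ is of projective type and $n_\tau\geq2$, then $H^0(Z_\tau\cap X,T_\tau)=0$.
\end{Corollary}
\begin{proof}
By Lemma \ref{nilp} the connected set $X_1$ lies in $Z_\tau$. By Lemma \ref{local} and Proposition \ref{chain} it meets every component of $Z_\tau$. As $Z_\tau$ is smooth, it is irreducible.

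Since $G^{ad}$ is simple over $\QQ$, a rational boundary component is a product of proper boundary components of all the factors of the domain. Those of a ball are points. So either $c\geq 3$, or $n=2$ and $Z_\tau=X_1\subset X$. In both cases the general complete intersection curves in $\pi(Z_\tau)$ lie in $X$, and they cover a dense subset of $Z_\tau$.

Let $C$ be the normalization of such a curve. By Lemmas \ref{numbers} and \ref{euler} we have $d=\deg M|_C>0$. Put
$$e=\lim_{r\to\infty}p^{-r}\mu_{\max}(F^{r*}T_\tau|_C).$$
This is finite, because $T_\tau|_C$ embeds in a direct sum of line bundles. The two sequences of Lemma \ref{euler} give $pe+d\leq\max(0,e)$. Hence $e<0$, and $T_\tau|_C$ has no non-zero section.
\end{proof}

\section{Hecke operators and semistability}\label{hecke}

The group $G(\Af^p)$ acts on the inverse limit of the special fibers over all levels $\sK^p$, compatibly with $\zeta$, $\mathcal P$ and $\Ig$. Let $X_\infty$ be a connected component of this limit lying over $X$. Fix a finite set of primes $\Sigma\supset\{2,p\}$ such that $\sK=\sK_\Sigma\prod_{\ell\notin\Sigma}\sK_\ell$, with all these $\sK_\ell$ hyperspecial.

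\begin{Lemma}\label{stab}
Let $x\in X_\infty(k)$ be ordinary. There is an element $\gamma\in\sK^p\cdot G(\Af^\Sigma)$ fixing $x$ such that any finite-dimensional subspace of $\widehat\cO_x$ stable under a positive power of $\gamma$ consists of constants.
\end{Lemma}
\begin{proof}
By (D) the canonical lift $\tilde x$ of $x$ is special. Over $\mathbb C$ write $\tilde x=[h,a]$, where $a\in G(\Af)$ and $h\in\cD$ factors through a $\QQ$-torus $H\subset G$. Let $s\in H(\QQ)$ be close to $1$ at the primes of $\Sigma$. Then the prime-to-$p$ part $\gamma$ of $a^{-1}sa$ lies in $\sK^pG(\Af^\Sigma)$ and fixes $\tilde x$. It acts on the tangent space at $\tilde x$ by $\Ad(s)^{-1}$.

The weights $\beta$ of $H$ on this tangent space are non-trivial, since the Hodge cocharacter of $h$ factors through $H$. Tori are unirational, so we can choose $s$ with $\beta(s)\neq1$ for all these weights. As $s$ is $p$-adically close to $1$, no $\beta(s)$ is a root of unity.

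Serre--Tate coordinates are functorial for prime-to-$p$ quasi-isogenies, so $\gamma$ acts on the formal torus at $x$ by a group automorphism. Let $\Lambda$ be the character group of this torus, a free $\ZZ_p$-module. Then
$$\widehat\cO_x=\varprojlim_r k[\Lambda/p^r\Lambda],$$
and no eigenvalue of $\gamma$ on $\Lambda$ is a root of unity.

Every element of $GL_m(k)$ has finite order. So it is enough to show that an element $f\in\widehat\cO_x$ fixed by a power of $\gamma$ is constant. Given $r\geq1$, choose a positive power $\delta$ of $\gamma$ which fixes $f$ and is the identity modulo $p^r$. Choose $r'\geq r$ such that $(\delta-1)\lambda\in p^{r'}\Lambda$ implies $\lambda\in p^r\Lambda$. On the fiber of $\Lambda/p^{r'}\Lambda\to\Lambda/p^r\Lambda$ over a non-zero class, $\delta$ has $p$-power order and no fixed point. So all its orbits there have size divisible by $p$. The coefficient of $f$ at that class is the sum of its coefficients along the fiber, and these are constant on orbits. Hence it is zero.
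\end{proof}

Since $c\geq2$, a coherent sheaf on $X$ has a well defined degree $c_1\cdot\omega^{n-1}$. Semistability refers to this degree. A bundle is strongly semistable if all its Frobenius pull-backs are semistable.

\begin{Proposition}\label{ss}
The bundle $T$ is strongly semistable of negative degree. In particular $H^0(X,T)=0$. The bundles $\End(T)$ and $\End(T)/\mathfrak l_X$ are semistable of degree zero. For the Siegel datum, $\EE$ is strongly semistable.
\end{Proposition}
\begin{proof}
Let $V$ be a representation of $L_k$ which is irreducible under $L^{sc}(\FF_p)$, and let $\cV$ be the associated bundle. Let $\cV'\subset\cV$ be its maximal destabilizing subsheaf. Its formation commutes with finite separable covers, so its pull-back to $X_\infty$ is preserved by the stabilizer of $X_\infty$ in $G(\Af^p)$.

Take an ordinary point $x$ at which $\cV'$ is a subbundle, and $\gamma$ as in Lemma \ref{stab}. Choose a section of $\Ig$ over $\widehat\cO_x$. It is fixed by a power of $\gamma$, and it trivializes $\cV$. In this trivialization $\cV'$ is a point of a Grassmannian of $V$, whose affine coordinates are fixed by a power of $\gamma$. So they are constant. It follows that $\cV'=V'\otimes\cO$ on a component of $\Ig$, for a non-zero subspace $V'\subset V$ stable under monodromy. By (D) we have $V'=V$. The same argument applies to the Frobenius twists of $V$, so $\cV$ is strongly semistable.

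If $p>2$ this applies to each $T_\tau$, and these have the same negative slope by Lemma \ref{numbers}. For the Siegel datum it applies to $\EE$ for any $p$. Tensor products of strongly semistable bundles are strongly semistable, by \cite{RR} and \cite[Theorem 6.1]{La}. For the Siegel datum, $T$ is a subbundle of $\EE^\vee\otimes\EE^\vee$ of the same slope. So in all cases $T$ and $\End(T)$ are strongly semistable.

The character $\det\mathfrak l$ is trivial on the center of $L$, hence trivial. So $\End(T)/\mathfrak l_X$ is a quotient of degree zero of $\End(T)$, and is semistable.
\end{proof}

\begin{Corollary}\label{bochner}
Every global section of $\End(T)$ or of $\End(T)/\mathfrak l_X$ is horizontal on $X^{ord}$.
\end{Corollary}
\begin{proof}
Let $\cV$ be one of these bundles. It is semistable of degree zero at every level. The subsheaf generated by its global sections therefore has degree zero, and is trivial outside codimension two. Hence $h^0(\cV)\leq\operatorname{rk}\cV$ at every level, and $H^0(X_\infty,\cV)$ is finite-dimensional.

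Trivialize $\cV$ by a section of $\Ig$ over $\widehat\cO_x$, for an ordinary point $x$. The coordinates of all the global sections span a finite-dimensional space, stable under a power of $\gamma$. By Lemma \ref{stab} they are constant.
\end{proof}

We now deal with the case excluded in Lemma \ref{nilp}.

\begin{Proposition}\label{disc}
Let $\tau$ be fixed by $\sigma$, with $n_\tau=1$. Then $Z_\tau$ is contained in $X$, every regular function on $X\setminus Z_\tau$ is constant, and $Z_\tau$ is universally connected.
\end{Proposition}
\begin{proof}
Put $Z=Z_\tau$. All factors of $G^{ad}$ are of type $A_1$, so $\pi(D)$ is finite, and the fibers over it are unions of components of $D$. The non-ordinary locus $X_{n-1}$ is a union of fibers and contains no component of $D$. Hence $Z\subset X$.

By Lemma \ref{euler} the normal bundle of $Z$ is torsion, so $h^0(X,\cO(mZ))$ grows at most linearly in $m$. Thus $R_0=\cO(X\setminus Z)$ has transcendence degree at most one. The same holds at every level, hence for the ring $R=\cO(X_\infty\setminus Z)$.

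Suppose that $R_0\neq k$. At any level we have $H^1(\oX,\QQ_\ell)=0$ for $\ell\neq p$. Indeed, over $\mathbb C$ the fundamental group is a quotient of an irreducible lattice in $PSL_2(\mathbb R)^n$ with $n\geq2$, and such a lattice has finite abelianization \cite{Mar}. So every curve dominated by one of these varieties is rational. Therefore each finitely generated subfield of $\operatorname{Frac}(R)$ other than $k$ is a rational function field in one variable.

The group $G^{sc}(\Af^\Sigma)$ acts trivially on connected components, so it acts on $R$. It is a restricted product of groups $SL_2(\Phi)$, with $\Phi$ a finite extension of $\QQ_\ell$ and $\ell\neq 2,p$. Let $J$ be an open pro-$\ell$ subgroup of such a factor. The field $\operatorname{Frac}(R)$ is a union of $J$-stable rational function fields. On each of them $J$ acts through a finite $\ell$-subgroup of $PGL_2(k)$, and such a subgroup is cyclic. So $[J,J]$ acts trivially on $R$. Since $SL_2(\Phi)$ has no proper non-central normal subgroup, it acts trivially. By continuity so does $G^{sc}(\Af^\Sigma)$.

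Let $\gamma$ be as in Lemma \ref{stab}. Commutators in $G(\Af^\Sigma)$ come from $G^{sc}(\Af^\Sigma)$. Hence $\gamma$ normalizes the group generated by $G^{sc}(\Af^\Sigma)$ and by the stabilizer of $X_\infty$ in $\sK^p$. The ring of invariants of this group in $R$ is $R_0$. So $\gamma$ preserves $R_0$, and with it each finite-dimensional space $H^0(X,\cO(mZ))$. Lemma \ref{stab} gives $R_0=k$, a contradiction.

Finally let $f:Y\to X^*$ be finite and surjective, with $Y$ irreducible. We may assume that $Y$ is normal. Suppose that $f^*Z=Z'+Z''$, with $Z'$ and $Z''$ disjoint non-zero effective Cartier divisors. Let $A$ be ample on $Y$, and choose positive integers $a,b$ such that $\Delta=aZ'-bZ''$ satisfies $\Delta\cdot A^{n-1}=0$. The normal bundles of $Z'$ and $Z''$ are numerically trivial, so $\Delta^2\cdot A^{n-2}=0$. By the Hodge index theorem $\Delta$ is numerically trivial \cite[Theorem 9.6.3]{Kl}, and hence torsion, as $k=\overline{\FF}_p$. Thus there is a non-constant regular function on $Y\setminus f^{-1}(Z)$. It is integral over $R_0=k$, which is absurd.
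\end{proof}

\section{Injectivity of Frobenius}\label{inj}

\begin{Lemma}\label{rankone}
Exclude the Siegel datum with $g=p=2$. If an $\FF_p$-rational element of $\mathfrak l$ has rank one and image in $U_o$, then $o=\{\tau\}$ with $\tau$ of projective type.
\end{Lemma}
\begin{proof}
The components of a rational element in the $\mathfrak l_\tau$, for $\tau\in o$, are conjugate and so have the same rank. Hence $o=\{\tau\}$. The elements of rank one form a non-empty closed $L$-stable subset of $\mathbb P(\mathfrak l_\tau)$. So one of them, say $\chi\otimes u$ with $\chi\in U_\tau^\vee$ and $u\in U_\tau$, spans a line stable under $B\cap L$.

Let $p>2$. Since $U_\tau$ is irreducible, $u$ and $\chi$ are highest weight vectors. So $\chi\otimes u$ has weight $\tilde\alpha-\alpha_\tau$, where $\tilde\alpha$ is the highest root of $\tau$. This weight is zero or a root. As $\tilde\alpha+\alpha_\tau$ is not a root, $\alpha_\tau$ is not orthogonal to $\tilde\alpha$. Outside type $A$, the only simple root not orthogonal to $\tilde\alpha$ has coefficient two in $\tilde\alpha$. So $\tau$ is of type $A$ and $\alpha_\tau$ is an end of the diagram, as claimed.

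Let $p=2$ and $g\geq3$. Then $U$ is the space of symmetric matrices, and $\mathfrak l$ consists of the maps
\begin{equation}\label{lsiegel}
S\mapsto aS+Sa^t+bS,
\end{equation}
with $a$ a matrix and $b$ a scalar. A vector of non-zero weight has $b=0$ and $a$ proportional to an off-diagonal elementary matrix, and its rank is at least $g-1\geq2$. A vector of weight zero has $a=\operatorname{diag}(a_i)$. Its eigenvalues are $b$, repeated $g$ times, and $a_i+a_j+b$ for $i<j$. If it has rank one, then $b=0$ and exactly one sum $a_i+a_j$ is non-zero. This is impossible, because $a_i+a_j=(a_i+a_l)+(a_j+a_l)$ for a third index $l$.
\end{proof}

\begin{Theorem}\label{injective}
The map $\phi$ is injective on $H^1(X,T)$.
\end{Theorem}
\begin{proof}
The case of the Siegel datum with $g=p=2$ is completed in Appendix \ref{app}. We may treat each summand $T_o$ separately. Let $(\xi_{ij})$ be a cocycle of $T_o$ on an affine cover, and assume that
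$$\phi(\xi_{ij})=v_i-v_j$$
for regular sections $v_i$ of $T_o$. On $X^{ord}$ the left hand side is horizontal. So the maps $y\mapsto\nabla_yv_i$ glue to a section $A$ of $\End(T)$ over $X^{ord}$, with image in $T_o$. We show that $A=0$, and then that $(\xi_{ij})$ is a coboundary.

\smallskip
\emph{Step 1: decomposition into eigenfunctions.} By \eqref{theta}, the sheaf $\cO_{\Ig}$ is the direct sum of the simultaneous eigensheaves $\cO_\chi$ of the $\theta_u$, where $\chi\in\Hom(U,\FF_p)$. The summand $\cO_0$ is the kernel of $d$. Fix $i$, put $v=v_i$, and write $v=\sum v_\chi$ on $\Ig$, with $v_\chi\in U\otimes\cO_\chi$. Then
\begin{equation}\label{fourier}
A=\sum_{\chi\neq0}\chi\otimes v_\chi.
\end{equation}
So $A$ has no component in $\End(U)\otimes\cO_0$. In particular, if $A$ is horizontal then $A=0$.

\smallskip
\emph{Step 2: $A$ lies in $\mathfrak l_X$.} Choose locally on $X$ a regular connection $\nabla'$ on $\mathcal P$. Since $\nabla$ is torsion free,
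$$A(y)=\nabla_vy-[v,y]=(\nabla_v-\nabla'_v)y+(\nabla'_vy-[v,y]).$$
The first term is given by a section of $\mathfrak l_X$ over the ordinary locus. The second is $\cO$-linear in $y$ and regular. Hence the class of $A$ in $\End(T)/\mathfrak l_X$ extends to $X$. By Corollary \ref{bochner} this class is horizontal. Comparing with \eqref{fourier} we get
\begin{equation}\label{inl}
\chi\otimes v_\chi\in\mathfrak l\otimes\cO_\chi\qquad\text{for all }\chi\neq0.
\end{equation}

\smallskip
\emph{Step 3: $A=0$.} Write $v_\chi=\sum u_m\otimes f_m$, with $u_m\in U$ and the $f_m$ linearly independent over $\FF_p$. By \eqref{inl} each $\chi\otimes u_m$ lies in $\mathfrak l$. Lemma \ref{rankone} then gives $A=0$, unless $o=\{\tau\}$ with $\tau$ of projective type.

Assume that we are in this case. The connection $\nabla$ on $T_\tau$ is the canonical connection of $F^*T_\tau$, transported by the linearization $\Phi$ of $\phi$. Its matrix is $-d\Phi\cdot\Phi^{-1}$. By Lemma \ref{local} it is regular outside $Z_\tau$, and so is $A$.

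If $n_\tau=1$, then by Step 2 $A$ is a section of $\End(T_\tau)=\cO$ over $X\setminus Z_\tau$. It is constant by Proposition \ref{disc}, and so zero by Step 1.

If $n_\tau\geq2$, the exponents in Lemma \ref{local} are $1$ and $2$. So $\Phi$ vanishes on $Z_\tau$, and $d\Phi\cdot\Phi^{-1}$ has at most a simple pole there. The restrictions of the $v_i$ to $Z_\tau\cap X$ therefore glue, and by Corollary \ref{ball} they vanish. It follows that $A=\nabla v_i$ is regular on $X$. It is horizontal by Corollary \ref{bochner}, and so zero by Step 1.

\smallskip
\emph{Step 4: conclusion for $p>2$.} As $v_i$ is horizontal, we have $v_i=\phi(w_i)$ for a unique section $w_i$ of $T_o$ over the ordinary locus, and $w_i-w_j=\xi_{ij}$. It remains to see that $w_i$ is regular at the generic points of the divisors $Z_\tau$. By Lemma \ref{local} the section $F^*w_i=\Phi^{-1}v_i$ has a pole of order at most two. This order is divisible by $p$, so there is no pole.

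\smallskip
\emph{Step 5: conclusion for $p=2$.} Suppose that $w_i$ has a pole at a generic point of the non-ordinary divisor, with uniformizer $t$. Multiplying $w_i$ by a positive power of $t$, we get a regular section $u$ with $u\not\equiv0\bmod t$ and $\phi(u)\equiv0\bmod t^2$. Let $\Theta$ be the endomorphism \eqref{phi2} of $\mathcal H$ defined by $u$. It is horizontal for the Gauss--Manin connection, it satisfies $\Theta^2=0$, and $\Theta\not\equiv0\bmod t$.

We work modulo $t^2$, an ideal preserved by all derivations. Then $\Theta$ preserves $\EE$. The maps it induces on $\EE$ and $\mathcal H/\EE$ are intertwined by the Kodaira--Spencer map $S_y:\EE\to\mathcal H/\EE$ of every vector field $y$. The $S_y$ run over all symmetric matrices, so both induced maps are the same scalar $b$. Write $\Theta=b+\Theta'$ with $\Theta':\mathcal H/\EE\to\EE$.

Horizontality now gives $\Theta'S_y=y(b)\,\mathrm{id}_{\EE}$. Take for $S_y$ the diagonal elementary matrices. As $g\geq2$, we get $\Theta'=0$. So $\Theta=b$ with $b^2\equiv0\bmod t^2$, and $\Theta\equiv0\bmod t$. This is a contradiction, so the $w_i$ are regular.
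\end{proof}

\section{Rigidity of Shimura varieties, and of $\cA_g$ over an arbitrary field}\label{final}

\begin{Theorem}\label{core}
Assume \emph{(H)}. Then $H^0(X,T)=0$ and $H^1(\oX,\oT)=0$. If $c\geq3$, then also $H^1(X,T)=0$.
\end{Theorem}
\begin{proof}
The first claim is part of Proposition \ref{ss}. By Theorem \ref{injective}, $\phi$ is injective on $H^1(X,T)$. It also fixes no non-zero class of $H^1(X,T_o)$, for any orbit $o$. If $o=\{\tau\}$ with $n_\tau=1$, this follows from Proposition \ref{fixed} with $S=Z_\tau$, by Proposition \ref{disc}. Otherwise it follows from Proposition \ref{fixed} with $S=X_1$, by Proposition \ref{chain} and Lemma \ref{nilp}. Lemma \ref{linear} now gives the last claim.

For any $c$, the same lemma shows that the image of $H^1(\oX,\oT)$ in $H^1(X,T)$ is zero. Let $\iota:X\to\oX$ be the inclusion, which is affine. As $H^0(X,T)=0$, we get an isomorphism
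$$H^0(\oX,\iota_*T/\oT)\cong H^1(\oX,\oT)$$
compatible with $\phi$. A non-zero element on the left has a pole along some component of $D$. By Lemma \ref{local}, $\phi$ is invertible at the generic point of that component, so it multiplies the order of the pole by $p$. This is impossible in a finite-dimensional space.
\end{proof}

\begin{Remark}\label{log}
For the Siegel datum, and more generally for PEL data of types $A$ and $C$, we have $\oT=T_{\oX}(-\log D)$ by \cite[IV.5.7]{FC} and \cite[Theorem 6.4.1.1]{Lan}. The cohomology of this bundle does not depend on the cone decomposition. So Theorem \ref{core} says that the pair $(\oX,D)$ has no non-trivial locally trivial deformations. This applies to Siegel threefolds, to Hilbert modular surfaces at odd good primes, and to Picard modular surfaces at odd good split primes.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{main1}]
Cohomology commutes with field extension, so it is enough to treat one field of each characteristic. Let $K=k$. For $N\geq3$, the vanishing statements are Theorem \ref{core} and Remark \ref{log}, since $c=g$.

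Let $K=\QQ$ and $N\geq3$. The logarithmic statement follows by semicontinuity. If $g\geq3$, the module $H^1(\cA_{g,N}^{\ZZ[1/N]},T)$ is finitely generated, by the finiteness theorem used in Lemma \ref{linear}. Its reduction modulo any $p\nmid N$ embeds in $H^1(\cA_{g,N}^{\FF_p},T)=0$. So it is zero, and the same argument applies to $H^0$.

For $N\leq2$ the stack $\cA_{g,N}^K$ is the quotient of a deeper level cover by a finite group. This case and that of the Satake compactification follow from the first two claims of Lemma \ref{formal}, whose proofs are valid over any field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Each $\QQ$-simple factor of the adjoint datum is the adjoint of a Hodge type datum $(G_i,\cD_i)$ which is unramified at $p$. By \cite[Lemma 3.4.13]{Ki} and \cite[Lemma 4.6.22]{KP}, we can choose these data so that $\prod G_i^{der}$ covers $G^{der}$, and so that the primes above $p$ of the reflex field of each adjoint factor split completely in the reflex field of $(G_i,\cD_i)$. Then each $(G_i,\cD_i)$ satisfies (H), with $c\geq3$.

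By the construction of integral canonical models \cite[Section 3.4]{Ki}, $X$ is the quotient, by a free action of a finite group, of a product of components of special fibers for the $(G_i,\cD_i)$, of suitable levels hyperspecial at $p$. We conclude by Theorem \ref{core} and Lemma \ref{formal}.
\end{proof}

\appendix
\section{Abelian surfaces in characteristic two}\label{app}

We finish the proof of Theorem \ref{injective} for the Siegel datum with $g=p=2$. The bundle $T$ of symmetric tensors in $\EE^\vee\otimes\EE^\vee$ is an extension
$$0\to\omega^{-1}\to T\to F^*\EE^\vee\to0.$$
Let $\eta:F^*\EE^\vee\to\EE^\vee$ be the Hasse--Witt map and $h=\det\eta$. Then $\phi$ acts on the subbundle by $y\mapsto hy^2$, and on the quotient by $y\mapsto F^*(\eta(y))$.

Let $Z\subset X$ be the divisor of $h$. The Schubert divisor of the Lagrangian Grassmannian is here a quadric cone. So $Z$ is normal, and smooth outside the finitely many superspecial points. It contains the supersingular locus $X_1$, hence it is irreducible by Proposition \ref{chain}. By that proposition and Lemma \ref{local}, its closure in $X^*$ has only finitely many boundary points.

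\begin{Lemma}\label{coker}
The sheaf $\mathcal N=\operatorname{coker}\eta$ has no non-zero global section.
\end{Lemma}
\begin{proof}
The sheaf $\mathcal N$ is torsion free on $Z$, and invertible outside the superspecial points. There it is the quotient of $\mathcal H|_Z$ by the sum of the Hodge and conjugate subbundles, while $\ker(\eta|_Z)$ is their intersection. These two line bundles are dual under the polarization. Taking determinants gives $\mathcal N^2\cong\omega|_Z$.

The components of $X_1$ are the lines of Moret-Bailly \cite{MB}. On such a line $\EE^\vee=\cO(1)\oplus\cO(-2)$, and $\eta$ kills $F^*\cO(1)$ for degree reasons. The Hasse--Witt map is nilpotent and generically non-zero there, so its image is generically $\cO(1)$. Thus the restriction of $\mathcal N$, modulo torsion, is $\cO(-2)$. So any section $\nu$ of $\mathcal N$ vanishes along $X_1$.

Suppose that $\nu\neq0$, and put $\lambda_i=c_i(\EE)$. The divisor of $\nu^2$ on $Z$ has degree $Z\cdot\lambda_1^2=\lambda_1^3$ and contains $2X_1$. By \cite{vdG} we have $[X_1]=(p-1)(p^2-1)\lambda_2=3\lambda_2$ and $2\lambda_2=\lambda_1^2$. So $2X_1$ has degree $3\lambda_1^3>\lambda_1^3$, a contradiction.
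\end{proof}

Let $\xi=(\xi_{ij})$ and $v_i$ be as in the proof of Theorem \ref{injective}. Steps 1 and 2 of that proof apply here. We denote images in $F^*\EE^\vee$ by a bar.

The map \eqref{lsiegel} induces the scalar $b$ on the two-dimensional quotient of $U$ corresponding to $F^*\EE^\vee$. So if it has rank one, then $b=0$ and its image is the line corresponding to $\omega^{-1}$. By \eqref{inl} we get $\bar v_\chi=0$ for $\chi\neq0$. Hence $\bar v_i$ is horizontal.

On $F^*\EE^\vee$ the connection $\nabla$ is the canonical one. So $\bar v_i=F^*v_i'$ for a regular section $v_i'$ of $\EE^\vee$, and $v_i'-v_j'=\eta(\bar\xi_{ij})$. The $v_i'$ define a global section of $\mathcal N$, which is zero by Lemma \ref{coker}. Thus $v_i'=\eta(y_i)$ with $y_i$ regular, and $\bar\xi_{ij}=y_i-y_j$.

The class of $\xi$ therefore comes from a class $\xi'\in H^1(X,\omega^{-1})$. By Proposition \ref{ss} we have $H^0(X,F^*\EE^\vee)=0$. So $H^1(X,\omega^{-1})$ embeds in $H^1(X,T)$, and $\phi(\xi')=0$. Write $h\,(\xi'_{ij})^2=u_i-u_j$. The restrictions of the $u_i$ to $Z$ glue to a section of $\omega^{-1}|_Z$. This is zero, because complete curves cover a dense subset of $Z$.

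Hence $u_i=hu_i'$ for sections $u_i'$ of $F^*\omega^{-1}$, with $u_i'-u_j'=(\xi'_{ij})^2$. Their derivatives for the canonical connection glue to a section of $\Omega_X\otimes\omega^{-2}$. This bundle is semistable by Proposition \ref{ss}, of slope $-\deg\omega<0$, so the section vanishes. Therefore $u_i'=w_i^2$ for regular sections $w_i$ of $\omega^{-1}$, and $\xi'_{ij}=w_i-w_j$. This completes the proof of Theorem \ref{injective}.

\end{document}
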